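\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\bE{\mathbf{E}}
\def\ind{\mathbf{1}}

\title[Exact persistence asymptotics]{Exact persistence asymptotics for Gaussian processes with stationary increments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider centered Gaussian processes with stationary increments, in discrete or continuous time, whose standard deviation $\sigma$ is regularly varying with index $H\in(0,1)$. Without further assumptions, we show that the persistence probability up to time $T$ is equivalent to a constant times $\sigma(T)/T$, and that the conditioned process converges. An integral test characterizes the monotone boundaries with this rate. For fractional Brownian motion we obtain $c_HT^{H-1}(1+O(T^{-\delta}))$ for every $H\in(0,1)$ and every $\delta<\min(H,1-H)$. An example shows that the logarithmic loss in the known general lower bound cannot be removed for non-Gaussian processes.
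\end{abstract}

\maketitle

\section{Introduction}

The persistence probability of a real process $Z$ is the probability that $Z$ stays below a given level during a long time interval. In discrete time it is
\[
\PP(Z_n^*\le b),\qquad\text{where } Z_n^*:=\max_{1\le k\le n}Z_k .
\]
For random walks, fluctuation theory gives an asymptotic equivalent. Without the Markov property one usually knows at best the exponent of decay; see the survey \cite{AS}.

The basic non-Markovian example is fractional Brownian motion $B_H$, for which Molchan \cite{Molchan} proved that $\PP(\max_{[0,T]}B_H\le1)=T^{H-1+o(1)}$. The error was reduced to logarithmic factors in \cite{Aurzada}; see also \cite{PR}. Aurzada, Guillotin-Plantard and P\`ene \cite[Theorems 2 and 4]{AGP} showed, for a large class of centered processes with stationary increments, that the persistence probability has order $\EE[Z_n^*]/n$, up to a loss in the lower bound. This loss is $\sqrt{\log n}$ when the increments have Gaussian tails. For Gaussian $Z$ with regularly varying $\sigma(n):=\|Z_n\|_2$ they obtained
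\begin{equation}\label{eq:AGP}
\PP(Z_n^*<0)\ge \frac{c\,\sigma(n)}{n\sqrt{\log n}},\qquad
\PP(Z_n^*\le b)\le \frac{C_b\,\sigma(n)}{n}\quad(b<0),
\end{equation}
and they reached the other levels under positivity conditions on the correlations. Lyu and Sivakoff \cite{LS} found the exact asymptotics of the persistence probability \emph{integrated} over the negative levels.

Recently, M\"onch \cite{Monch} proved that $\PP(\max_{[0,T]}B_H\le1)\sim c_HT^{H-1}$ when $H<1/2$. In that range he also constructed $B_H$ conditioned to be negative on both sides of the origin. His proof uses the multivariate total positivity of $B_H$ for $H<1/2$. For $H>1/2$, the best bounds known to us are $cT^{H-1}(\log T)^{-1/(2H)}$ and $CT^{H-1}$, from \cite[Theorem 12]{AGP}.

Here we prove that, for every centered Gaussian process with stationary increments such that $\sigma$ is regularly varying with index $H\in(0,1)$,
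\[
\PP(Z_n^*\le b)\sim V(b)\,H\,\frac{\EE[Z_n^*]}{n}\qquad\text{for all }b\in\RR,\quad\text{with }0<V(b)<\infty .
\]
Nothing is assumed about the sign of the correlations, and the spectral measure may be singular. The result also holds in continuous time, for positive levels, and thus covers fractional Brownian motion for all $H$. In that case we also obtain a polynomial error term. Moreover, we determine the monotone moving boundaries that preserve the rate. This extends the integral test of Uchiyama \cite{Uchiyama} for Brownian motion; for $B_H$, moving boundaries were studied with subpolynomial losses in \cite{AB}. The constants that we obtain are not explicit, and we do not treat the random scenery models of \cite{AGP}.

The proof shows that constraints at distant scales have little influence on the conditioned process. We realize two conditioned laws with the same Brownian motion, by means of F\"ollmer's drift \cite{Follmer,Lehec}, and apply an energy estimate with a cutoff that is linear in $\log t$. The use of common noise and convexity is inspired by the uniqueness proof of Funaki and Spohn \cite{FS} for gradient Gibbs measures. The error term comes from a weighted estimate in the manner of Combes and Thomas \cite{CT}. The rate itself is identified through the expected maximum, as in \cite{AGP,LS}.

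Section~\ref{sec:general} contains the general results and their proofs. Section~\ref{sec:fbm} deals with sums of stationary sequences and with fractional Brownian motion. In Section~\ref{sec:example} we show that the factor $\sqrt{\log n}$ in the general theorem of \cite{AGP} is needed for some non-Gaussian processes.

\section{General results for Gaussian processes}\label{sec:general}

Let $\TT=\ZZ$ or $\TT=\RR$. All times belong to $\TT$, and time intervals are intersected with $\TT$. Let $Z=(Z_t)_{t\in\TT}$ be a centered Gaussian process with stationary increments and $Z_0=0$, with continuous paths if $\TT=\RR$. (A process defined only for $t\ge0$ has such a two-sided extension.) Our only assumption is that
\begin{equation}\label{eq:RV}
\sigma(t):=\|Z_t\|_2\ \text{ is regularly varying at $+\infty$ with index }H\in(0,1).
\end{equation}
We write $M_T:=\max_{[0,T]}Z$ and $\mu_H:=\EE[\max_{[0,1]}B_H]$, where $\EE[B_H(1)^2]=1$.

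\subsection{Asymptotics of the persistence probability}

A \emph{boundary} is a function $f:[0,\infty)\to\RR$. If $\TT=\RR$, we require that $f$ be continuous and that $f(0)>0$. For $j\ge0$ let $I_j:=[2^j,2^{j+1})$ and $a_j:=\sigma(2^j)$, and set
\[
p_T(f):=\PP\big(Z\le f\text{ on }(0,T]\big),\qquad
\|f\|:=\sum_{j\ge0}\frac1{a_j}\sup_{I_j}|f| .
\]
For instance, $\|f\|<\infty$ if $f(t)=O(t^{H-\varepsilon})$ for some $\varepsilon>0$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:RV}, and let $f$ be a boundary with $\|f\|<\infty$. Then there is $V(f)\in(0,\infty)$ such that, as $T\to\infty$,
\[
p_T(f)\sim V(f)\,H\,\frac{\EE[M_T]}{T}\sim V(f)\,H\mu_H\,\frac{\sigma(T)}{T}.
\]
Moreover, the law of $Z$ given $\{Z\le f\text{ on }(0,T]\}$ converges weakly for the topology of locally uniform convergence. If $\TT=\ZZ$, the constant boundaries satisfy $\int_{-\infty}^0V(b)\,db=1$.
\end{thm}

For monotone $f$, the condition $\|f\|<\infty$ is equivalent to $\sum_{n\ge1}|f(n)|/(n\sigma(n))<\infty$. It is then also necessary.

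\begin{thm}[Integral test]\label{thm:test}
Assume \eqref{eq:RV}, and let $f$ be a monotone boundary with $\|f\|=\infty$. Then $Tp_T(f)/\sigma(T)$ tends to $+\infty$ if $f$ is nondecreasing, and to $0$ if $f$ is nonincreasing.
\end{thm}

\subsection{Preliminary estimates}

Positive constants $c,C$ may depend on the law of $Z$ and change from line to line. We use the following classical facts, in which $G$ is a centered Gaussian vector.
\begin{itemize}
\item \emph{Cameron--Martin formula.} If $Y$ is a finite linear combination of values of $Z$ and $h(t)=\EE[Z_tY]$, then $\EE[F(Z+h)]=\EE[F(Z)e^{Y-\EE[Y^2]/2}]$ for measurable $F\ge0$.
\item \emph{Pr\'ekopa's theorem} \cite{Prekopa}. If $E$ is closed and convex, then $x\mapsto\PP((G,x)\in E)$ is log-concave.
\item \emph{Gaussian correlation inequality} \cite{Royen}. If $E,E'$ are closed, convex and symmetric, then $\PP(G\in E\cap E')\ge\PP(G\in E)\PP(G\in E')$.
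\item \emph{Concentration} \cite[Chapter 2]{Ledoux}. If $\nu$ is a standard Gaussian law conditioned on a convex set of positive measure and $\phi$ is $1$-Lipschitz, then $\nu(\phi\ge\nu(\phi)+x)\le e^{-x^2/2}$ for $x\ge0$.
\end{itemize}

Since $\sigma$ is unbounded, it has no period, so $\sigma(t)>0$ for $t\ne0$. Let $\bar\sigma(x):=\max_{|t|\le x}\sigma(t)$ and $\alpha:=\frac12\min(H,1-H)$. By the uniform convergence theorem and Potter's bounds \cite[Section 1.5]{BGT}, we have $\bar\sigma(t)\sim\sigma(t)$ and
\begin{equation}\label{eq:potter}
c\,(y/x)^{\alpha}\le\bar\sigma(y)/\bar\sigma(x)\le C\,(y/x)^{1-\alpha},\qquad1\le x\le y .
\end{equation}
For $s,t\in\TT$ put $j(t):=\lfloor\log_2\max(|t|,1)\rfloor$ and
\[
K(s,t):=\EE[Z_sZ_t],\qquad K^e(s,t):=\tfrac12\big(K(s,t)+K(s,-t)\big).
\]
For a finitely supported $\eta:\TT\to\RR$ we write
\[
K\eta(t):=\sum_sK(t,s)\eta(s),\qquad\langle\eta,z\rangle:=\sum_t\eta(t)z(t),\qquad|\eta|_j:=a_j\sum_{t\in I_j}|\eta(t)| .
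\]

\begin{lem}\label{lem:cov}
Let $\gamma:=\alpha/2$.
\begin{itemize}
\item[(a)] $|K(s,t)|\le Ca_{j(s)}a_{j(t)}2^{-\gamma|j(s)-j(t)|}$ for all $s,t\in\TT$.
\item[(b)] $K$ is nonsingular on finite subsets of $\TT\setminus\{0\}$. We have $K^e(s,t)>0$ for $s,t\neq0$, and $K^e\ge ca_j^2$ on $I_j\times I_j$. For every finitely supported $\eta\ge0$,
\begin{equation}\label{eq:copos}
\sum_{j\ge0}|\eta|_j^2\le C\langle\eta,K\eta\rangle .
\end{equation}
\item[(c)] $\EE[\max_{[0,T]}|Z|]\le C\sigma(T)$ for $T\ge1$, and $\EE[M_T]\sim\mu_H\sigma(T)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose that $x:=\max(|s|,1)\le y:=\max(|t|,1)$, and let $N:=\lfloor\sqrt{y/x}\rfloor$. For $0\le k<N$,
\[
K(s,t)=\EE\big[(Z_{(k+1)s}-Z_{ks})(Z_{ks+t}-Z_{ks})\big],\qquad
\|Z_{ks+t}-Z_{ks}-Z_t\|_2\le2\bar\sigma(Nx).
\]
Averaging over $k$ and using \eqref{eq:potter}, we get
\[
|K(s,t)|\le N^{-1}\bar\sigma(Nx)\bar\sigma(y)+2\bar\sigma(x)\bar\sigma(Nx)\le CN^{-\alpha}\bar\sigma(x)\bar\sigma(y).
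\]

(b) As $\sigma(t)=o(t)$, the spectral representation reads $\sigma(t)^2=2\int(1-\cos t\theta)\rho(d\theta)$. Here $\rho$ is a measure on $(0,\pi]$ or on $(0,\infty)$ that integrates $\min(1,\theta^2)$. Since $\sigma$ is unbounded, $\rho$ is infinite, so its support accumulates at $0$. We have
\[
\langle\eta,K\eta\rangle=\int\Big|\sum_t\eta(t)(1-e^{it\theta})\Big|^2\rho(d\theta),\qquad
K^e(s,t)=\int(1-\cos s\theta)(1-\cos t\theta)\,\rho(d\theta).
\]
A nonzero entire function has isolated zeros. This gives the nonsingularity of $K$ and the positivity of $K^e$. Keeping only the real part of the sum gives $\langle\eta,K\eta\rangle\ge\langle\eta,K^e\eta\rangle$. Next,
\[
4K^e(s,t)=2\sigma(s)^2+2\sigma(t)^2-\sigma(s+t)^2-\sigma(s-t)^2 .
\]
By the uniform convergence theorem, $a_j^{-2}K^e(s,t)-K_H^e(2^{-j}s,2^{-j}t)\to0$ uniformly on $I_j\times I_j$, where $K^e_H$ is the corresponding kernel of $B_H$. That kernel is continuous, and it is positive on $[1,2]^2$ by the argument just given. Thus $K^e\ge ca_j^2$ on $I_j\times I_j$ for large $j$, and for the remaining $j$ by compactness. For $\eta\ge0$, we obtain \eqref{eq:copos} by keeping in $\langle\eta,K^e\eta\rangle$ only the pairs of times in a common block $I_j$.

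(c) Fix $p>1/\alpha$. For $t\in[0,2^j]$, the binary expansion of $\lfloor t\rfloor$ writes $Z_t$ as the sum of $Z_t-Z_{\lfloor t\rfloor}$ and of at most one increment over a dyadic interval of each length $2^i$, $0\le i\le j$. Since $\max_{[0,1]}|Z|$ has moments of all orders,
\[
\Big\|\max_{[0,2^j]}|Z|\Big\|_p\le C2^{j/p}+C\sum_{i=0}^j2^{(j-i)/p}a_i\le Ca_j .
\]
This proves the first claim. With $t_k:=\lfloor kT/N\rfloor$ and $T\ge N$, it also gives
\[
0\le\EE[M_T]-\EE\Big[\max_{0\le k\le N}Z_{t_k}\Big]\le CN^{1/p}\bar\sigma(T/N+1)\le CN^{1/p-\alpha}\sigma(T).
\]
The covariance matrix of $(Z_{t_k}/\sigma(T))_{k\le N}$ converges to that of $(B_H(k/N))_{k\le N}$. Let $T\to\infty$ and then $N\to\infty$.
\end{proof}

We will use the following variables and their Cameron--Martin shifts:
\begin{equation}\label{eq:Y}
Y_j:=\frac{Z_{2^j}+Z_{-2^j}}{2a_j},\qquad h_j(t):=\EE[Z_tY_j]=\frac{K^e(t,2^j)}{a_j}\ge ca_j\ind_{I_j}(t).
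\end{equation}
For a set $A$ of positive times, let $P_A(f):=\PP(Z\le f\text{ on }A)$, and let $\nu_A^f$ be the law of the whole path $Z$ given this event. If $A$ is finite, $\log P_A$ is a smooth concave function on $\RR^A$. We denote its gradient, extended by zero outside $A$, by $\lambda_A^f\ge0$. Differentiating the Cameron--Martin formula gives
\begin{equation}\label{eq:mean}
\nu_A^f(Z_t)=-K\lambda_A^f(t),\qquad t\in\TT .
\end{equation}
For $L\ge0$, let $\mathcal F_L$ be the convex set of functions $f:[1,\infty)\to\RR$ such that $f\ge-La_j$ on $I_j$ for all $j$.

\begin{lem}\label{lem:cost}
If $f\in\mathcal F_L$ and the finite set $A\subset[1,\infty)$ meets at most $N$ blocks $I_j$, then $P_A(f)\ge e^{-C_LN}$.
\end{lem}

\begin{proof}
Let $j$ run over the blocks that meet $A$. By Lemma~\ref{lem:cov}(c), there is $C'$ such that $\PP(\sup_{I_j}|Z|\le C'a_j)\ge1/2$ for all $j$. Let $E$ be the set of paths $z$ with $|z|\le C'a_j$ on $A\cap I_j$ for all $j$. The correlation inequality gives $\PP(Z\in E)\ge2^{-N}$.

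By \eqref{eq:Y}, we can choose $\kappa=\kappa(L)$ so that $h:=\kappa\sum_jh_j\ge(C'+L)a_j$ on each of these blocks. The variable $Y:=\kappa\sum_jY_j$ satisfies $\EE[Y^2]\le C\kappa^2N$ by Lemma~\ref{lem:cov}(a). Since $E$ is symmetric,
\[
P_A(f)\ge\PP(Z+h\in E)=e^{-\EE[Y^2]/2}\,\EE[\ind_E(Z)\cosh Y]\ge e^{-C\kappa^2N}2^{-N}.\qedhere
\]
\end{proof}

\subsection{Coupling of the conditioned laws}

Fix finite sets $A\subset A'\subset(0,\infty)$, a finite set $D\subset\TT\setminus\{0\}$ containing $A'$, and $f:A'\to\RR$. Fix a smooth convex function $\psi$ that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$ and is affine on $[1,\infty)$. For $\beta>0$ put
\[
U_A(x):=\beta\sum_{t\in A}\psi\big(x(t)-f(t)\big),\qquad x\in\RR^D .
\]
Let $\nu_{A,\beta}$ be the probability measure with density proportional to $e^{-U_A}$ with respect to the law of $(Z_t)_{t\in D}$. By dominated convergence, $\nu_{A,\beta}(\phi)\to\nu_A^f(\phi)$ as $\beta\to\infty$, for every Lipschitz function $\phi$ on $\RR^D$.

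Let $(W_r)_{0\le r\le1}$ be a Brownian motion in $\RR^D$ with covariance matrix $K$. For a process $(\Xi_r)_{0\le r\le1}$ we write $\bE[\Xi]:=\EE\int_0^1\Xi_r\,dr$. Part (a) below is the standard construction of F\"ollmer's drift \cite{Follmer,Lehec}.

\begin{lem}\label{lem:coupling}
There are bounded martingales $\Lambda^A,\Lambda^{A'}$ in the filtration of $W$, with values in $[0,\infty)^D$ and vanishing outside $A$ and $A'$ respectively, with the following properties.
\begin{itemize}
\item[(a)] The vector $X^A:=W_1-\int_0^1K\Lambda^A_r\,dr$ has law $\nu_{A,\beta}$, and
\begin{equation}\label{eq:energy}
\bE\langle\Lambda^A,K\Lambda^A\rangle\le-2\log P_A(f).
\end{equation}
The vector $\Lambda_0^A$ is deterministic and tends to $\lambda_A^f$ as $\beta\to\infty$. The same holds for $A'$.
\item[(b)] The martingale $\zeta:=\Lambda^{A'}-\Lambda^A$ satisfies
\begin{equation}\label{eq:sign}
\bE\big[\zeta(t)\,K\zeta(t)\big]\le0\qquad\text{for every }t\in A .
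\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Let $u(r,x):=-\log\EE[e^{-U_A(x+W_{1-r})}]$. Its derivatives in $x$ of each positive order are bounded, because those of $U_A$ are. The gradient $\nabla u$ is nonnegative and vanishes outside $A$, and
\[
\partial_ru+\tfrac12\operatorname{tr}(K\nabla^2u)=\tfrac12\langle\nabla u,K\nabla u\rangle .
\]
Let $X$ be the strong solution of $dX_r=dW_r-K\nabla u(r,X_r)\,dr$ with $X_0=0$, and set $\Lambda_r^A:=\nabla u(r,X_r)$. By Girsanov's theorem, $X$ has the law of $W$ weighted by the martingale $e^{u(0,0)-u(r,W_r)}$. Hence $X^A=X_1$ has law $\nu_{A,\beta}$. It\^o's formula gives
\[
d\Lambda_r^A=\nabla^2u(r,X_r)\,dW_r,\qquad
du(r,X_r)=\langle\Lambda_r^A,dW_r\rangle-\tfrac12\langle\Lambda_r^A,K\Lambda_r^A\rangle\,dr .
\]
So $\Lambda^A$ is a martingale, and \eqref{eq:energy} follows from $u(1,\cdot)\ge0$ and $u(0,0)\le-\log P_A(f)$. By \eqref{eq:mean}, $K\Lambda_0^A=-\EE[X^A]\to K\lambda_A^f$ as $\beta\to\infty$. Since $K$ is nonsingular on $A$, this proves (a).

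Construct $\Lambda^{A'}$ in the same way from the same $W$. For $t\in A$, the martingale property gives
\[
\bE\big[\zeta(t)K\zeta(t)\big]=\EE\Big[\zeta_1(t)\int_0^1K\zeta_r(t)\,dr\Big]
=-\EE\big[\zeta_1(t)\big(X^{A'}(t)-X^A(t)\big)\big].
\]
Here $\zeta_1(t)=\beta\psi'(X^{A'}(t)-f(t))-\beta\psi'(X^A(t)-f(t))$. As $\psi'$ is nondecreasing, (b) follows.
\end{proof}

Since \eqref{eq:sign} holds at each time $t$ separately, it can be summed against any nonnegative weight. This leads to our main estimate. For $i\ge0$ and a path $z$, let
\[
N_i(z):=\sup_{t\in\TT}\frac{|z(t)|}{a_{j(t)}\,(1+|j(t)-i|)} .
\]

\begin{prop}\label{prop:local}
Let $f\in\mathcal F_L$, let $A\subset[1,\infty)$ be finite, and let $i\ge0$. Put $A_J:=\{t\in A:|j(t)-i|<J\}$. If $\phi$ depends on finitely many coordinates and $|\phi(z)-\phi(z')|\le N_i(z-z')$, then for every integer $J\ge0$,
\[
\big|\nu_A^f(\phi)-\nu_{A_J}^f(\phi)\big|\le C_L\,(1+J)^{-1/2}.
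\]
The constant $C_L$ does not depend on $f$, $A$, $i$ or $\phi$.
\end{prop}

\begin{proof}
Let $J\ge1$. Apply Lemma~\ref{lem:coupling} to the pair $A_J\subset A_{2J}$, with $D$ containing the nonzero times on which $\phi$ depends. Both sets meet at most $4J$ blocks. Applying \eqref{eq:copos}, \eqref{eq:energy} and Lemma~\ref{lem:cost} to each of the two nonnegative martingales, we get
\begin{equation}\label{eq:mass}
\bE\sum_k|\zeta|_k^2\le C_LJ .
\end{equation}
Let $w(t):=(1-|j(t)-i|/J)^+$. By the symmetry of $K$, we have the usual localization identity
\[
\langle w\zeta,K(w\zeta)\rangle=\sum_tw(t)^2\zeta(t)K\zeta(t)-\frac12\sum_{s,t}\big(w(s)-w(t)\big)^2K(s,t)\zeta(s)\zeta(t).
\]
As $w$ vanishes on $A_{2J}\setminus A_J$, the first sum has nonpositive $\bE$-expectation by \eqref{eq:sign}. By Lemma~\ref{lem:cov}(a), the second sum is bounded in absolute value by
\[
\frac C{J^2}\sum_{k,l}(k-l)^22^{-\gamma|k-l|}|\zeta|_k|\zeta|_l\le\frac C{J^2}\sum_k|\zeta|_k^2 .
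\]
Therefore
\begin{equation}\label{eq:small}
\bE\langle w\zeta,K(w\zeta)\rangle\le C_L/J .
\end{equation}
Now write $\zeta=w\zeta+(1-w)\zeta$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:cov}(a) give, for all $t$,
\[
|K\zeta(t)|\le\sigma(t)\langle w\zeta,K(w\zeta)\rangle^{1/2}+Ca_{j(t)}\sum_k2^{-\gamma|k-j(t)|}\frac{|k-i|}J|\zeta|_k .
\]
Hence $N_i(K\zeta)\le C\langle w\zeta,K(w\zeta)\rangle^{1/2}+CJ^{-1}\max_k|\zeta|_k$. By \eqref{eq:mass} and \eqref{eq:small},
\[
\EE\big|\phi(X^{A_{2J}})-\phi(X^{A_J})\big|\le\bE[N_i(K\zeta)]\le C_LJ^{-1/2}.
\]
Letting $\beta\to\infty$ yields $|\nu^f_{A_{2J}}(\phi)-\nu^f_{A_J}(\phi)|\le C_LJ^{-1/2}$. Summing along $J,2J,4J,\dots$ proves the claim for $J\ge1$.

For $J=0$ it remains to compare $A_0=\emptyset$ with $A_1$. For this pair $\zeta=\Lambda^{A_1}$ and $N_i(K\zeta)\le C\langle\zeta,K\zeta\rangle^{1/2}$. Thus $\bE[N_i(K\zeta)]\le C_L$ by \eqref{eq:energy} and Lemma~\ref{lem:cost}.
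\end{proof}

\begin{coro}\label{cor:lip}
For all finite $A\subset[1,\infty)$ and all $f,g\in\mathcal F_L$,
\begin{equation}\label{eq:lip}
\sup_i|\lambda_A^f|_i\le C_L\qquad\text{and}\qquad|\log P_A(f)-\log P_A(g)|\le C_L\|f-g\| .
\end{equation}
\end{coro}

\begin{proof}
Proposition~\ref{prop:local} with $J=0$ and $\phi=Y_i$ gives $|\nu_A^f(Y_i)|\le C_L$. By \eqref{eq:mean} and \eqref{eq:Y}, we have $-\nu_A^f(Y_i)=\langle\lambda_A^f,h_i\rangle\ge c|\lambda_A^f|_i$. The second bound follows by integrating the gradient along the segment from $g$ to $f$.
\end{proof}

\subsection{Proofs of the general results}

We abbreviate $P_T:=P_{[1,T]}$ and $\nu_T^f:=\nu_{[1,T]}^f$. Suppose that $\TT=\RR$ and that $f\in\mathcal F_L$ is continuous. Let finite sets $A$ increase to a dense subset of $[1,T]$. Then $P_A(f)$ decreases to $P_T(f)$, which is positive by Lemma~\ref{lem:cost}. Hence $\nu_A^f\to\nu_T^f$ in total variation, with uniformly bounded densities. Thus Proposition~\ref{prop:local} and the second bound in \eqref{eq:lip} hold for $A=[1,T]$ and continuous $f,g$. Log-concavity and concentration pass to the limit in the same way. When $\TT=\ZZ$, every function is regarded as continuous.

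\begin{lem}\label{lem:conv}
Let $f\in\mathcal F_L$ be continuous.
\begin{itemize}
\item[(a)] As $T\to\infty$, $\nu_T^f$ converges weakly to a law $\nu^f$ for the locally uniform topology.
\item[(b)] Let $Q\subset[0,\infty)$ be a compact interval, and let $g$ be continuous on $Q$, with $g(0)>0$ if $0\in Q$. Then $\{z\le g\text{ on }Q\}$ is a $\nu^f$-continuity set of positive measure.
\item[(c)] $\nu_T^f(\max_{[0,1]}|Z|\ge x)\le C_Le^{-cx^2}$ for all $x\ge0$ and $T\ge1$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $\phi$ be bounded and $1$-Lipschitz for the uniform norm on $[-R,R]$. This norm is at most $C_RN_0$. Apply Proposition~\ref{prop:local} with $i=0$; if $\TT=\RR$, first compose $\phi$ with a polygonal interpolation and then let the mesh tend to zero. We obtain
\[
\big|\nu_T^f(\phi)-\nu^f_{[1,2^J)}(\phi)\big|\le C_{L,R}\,J^{-1/2},\qquad T\ge2^J .
\]
So the restrictions of $\nu_T^f$ to $[-R,R]$ are Cauchy for the bounded Lipschitz metric, which is complete. As $R$ is arbitrary, (a) follows.

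(b) The function $G_T(x):=\nu_T^f(\max_Q(Z-g)\le x)$ is log-concave by Pr\'ekopa's theorem. Let $\varepsilon:=g(0)/2$ if $0\in Q$, and $\varepsilon:=1$ otherwise. The function $h_0$ is continuous, and positive away from $0$. Hence every continuous path vanishing at $0$ belongs, for large $\kappa$, to the open set
\[
O_\kappa:=\Big\{z:\max_Q(z-\kappa h_0-g)<-\varepsilon\Big\}.
\]
Fix $\kappa>0$ with $\nu^f(O_\kappa)>0$. Subtracting $\kappa h_0$ preserves the constraint $z\le f$ on $[1,T]$. So the Cameron--Martin formula gives
\[
G_T(-\varepsilon)\ge\nu_T^f\big(\ind_{O_\kappa}\,e^{\kappa Y_0-\kappa^2\EE[Y_0^2]/2}\big).
\]
The integrand is nonnegative and lower semicontinuous, so $\liminf_TG_T(-\varepsilon)>0$ by (a). For large $T$, the concave, nondecreasing and nonpositive functions $\log G_T$ are therefore uniformly bounded and uniformly Lipschitz on $[-\varepsilon/2,\infty)$. It follows that, under $\nu^f$, the variable $\max_Q(Z-g)$ has no atom at $0$ and is negative with positive probability.

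(c) Proposition~\ref{prop:local} with $i=J=0$ gives $\nu_T^f(\max_{[0,1]}|Z|)\le C_L$. On any finite grid, this maximum is a $\bar\sigma(1)$-Lipschitz function of a standard Gaussian vector. The concentration inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: Ratio limits.} We claim that, for continuous $f$ with $\|f\|<\infty$,
\begin{equation}\label{eq:ratio}
\lim_{T\to\infty}P_T(f)/P_T(0)\quad\text{exists in }(0,\infty).
\end{equation}
Suppose first that $f$ vanishes outside $[1,R]$. For $T\ge R$,
\[
\frac{P_T(f)}{P_T(0)}=\frac{\nu_T^{f^+}(Z\le f\text{ on }[1,R])}{\nu_T^{f^+}(Z\le0\text{ on }[1,R])},
\]
and Lemma~\ref{lem:conv}(a),(b) gives \eqref{eq:ratio}. In general, choose continuous compactly supported $f_k$ with $|f_k|\le|f|$ and $\|f-f_k\|\to0$. All these functions belong to $\mathcal F_{\|f\|}$. By \eqref{eq:lip}, $\log P_T(f_k)-\log P_T(f)\to0$ uniformly in $T$, and \eqref{eq:ratio} follows.

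\emph{Step 2: Identification of the rate.} As $Z$ is centered with stationary increments, $\EE[\max_{[1,T]}Z]=\EE[M_{T-1}]$. Hence
\begin{equation}\label{eq:m}
m_T:=\EE[M_T]-\EE[M_{T-1}]=\int_\RR\PP\Big(\max_{[1,T]}Z\le b<M_1\Big)\,db .
\end{equation}
(In discrete time this is the identity of \cite{LS}.) Thus $m_T$ is nonincreasing, and $\sum_{k=1}^nm_k=\EE[M_n]$. Lemma~\ref{lem:cov}(c) and the monotone density theorem \cite[Theorem 1.7.2]{BGT} give $m_T\sim H\mu_H\sigma(T)/T$. On the other hand,
\[
\frac{m_T}{P_T(0)}=\int_\RR\frac{P_T(b)}{P_T(0)}\,\nu_T^b(M_1>b)\,db .
\]
For $b<0$ the integrand equals $P_T(b)/P_T(0)$. It has a positive limit by \eqref{eq:ratio}, and it is at most $\nu_T^0(Z_1\le b)\le Ce^{-cb^2}$. For $b>0$ it converges by \eqref{eq:ratio} and Lemma~\ref{lem:conv}(b). It is then at most $Ce^{Cb-cb^2}$, by \eqref{eq:lip} and Lemma~\ref{lem:conv}(c), both used with $L=0$.

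By dominated convergence, $m_T/P_T(0)$ has a limit in $(0,\infty)$. By \eqref{eq:ratio}, so does $P_T(f)/m_T$.

\emph{Step 3: Conclusion.} If $\TT=\ZZ$, then $p_T(f)=P_T(f)$, and the conditioned law is $\nu_T^f$. Moreover the integrand in \eqref{eq:m} vanishes for $b\ge0$, so dominated convergence gives $\int_{-\infty}^0V(b)\,db=1$. If $\TT=\RR$, then
\begin{equation}\label{eq:pP}
p_T(f)=P_T(f)\,\nu_T^f\big(Z\le f\text{ on }[0,1]\big).
\end{equation}
By Lemma~\ref{lem:conv}(a),(b), the last factor has a positive limit, and $\nu_T^f$ conditioned on this event converges weakly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Let $c_0:=e^{-C_2}$, where $C_2$ is the constant in \eqref{eq:lip} for $L=2$. On $[1,\infty)$ put $g:=\min(|f-f(0)|,\varepsilon\bar\sigma)$, with $\varepsilon>0$ so small that $g\le c_0a_j/2$ on $I_j$ for all $j$. Then $g$ is continuous and nondecreasing, and $\sum_jg(2^j)/a_j=\infty$.

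Let $A\subset[1,T]$ be finite and contain every power of $2$ in $[1,T]$. Let $x$ be a real number with $|x|\le1$, and put $\lambda:=\lambda_A^{xg}$. Take $t=2^j\in A$. Lowering the boundary by $a_j$ at the single time $t$, we get from \eqref{eq:lip} that $\nu_A^{xg}(Z_t\le xg(t)-a_j)\ge c_0$. Also $Z_t\le xg(t)$ almost surely under this law. Hence, by \eqref{eq:mean} and Lemma~\ref{lem:cov}(a),
\[
\frac{c_0a_j}2\le-\nu_A^{xg}(Z_t)=K\lambda(t)\le Ca_j\sum_i2^{-\gamma|i-j|}|\lambda|_i .
\]
Since $\sup_i|\lambda|_i\le C$, there are $k$ and $c$, independent of $A,T,x$, such that $\sum_{i:|i-j|\le k}|\lambda|_i\ge c$ whenever $2^j\le T$. By the monotonicity of $g$ and \eqref{eq:potter},
\begin{align*}
\frac d{dx}\log P_A(xg)=\langle\lambda,g\rangle
&\ge\frac1{2k+1}\sum_{k\le j\le\log_2T}\ \sum_{i:|i-j|\le k}|\lambda|_i\frac{g(2^i)}{a_i}\\
&\ge c\sum_{0\le j\le\log_2T-k}\frac{g(2^j)}{a_j}.
\end{align*}
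Integrate in $x$, and let $A$ increase to a dense subset of $[1,T]$. We find that $P_T(g)/P_T(0)\to\infty$ and $P_T(-g)/P_T(0)\to0$.

If $f$ is nonincreasing, then $p_T(f)\le P_T(f(0)-g)\le CP_T(-g)$ by \eqref{eq:lip}. If $f$ is nondecreasing, then $P_T(f)\ge P_T(f(0)+g)\ge cP_T(g)$. In that case $f\in\mathcal F_L$ for some $L$, so $p_T(f)\ge cP_T(f)$ for large $T$; when $\TT=\RR$ this follows from \eqref{eq:pP} and Lemma~\ref{lem:conv}. Finally, $P_T(0)$ has order $\sigma(T)/T$ by Step 2 above.
\end{proof}

\section{Stationary Gaussian sequences and fractional Brownian motion}\label{sec:fbm}

We first record what Theorem~\ref{thm:main} gives under the hypotheses of \eqref{eq:AGP}.

\begin{coro}[Sums of stationary sequences]
Let $(X_i)$ be a stationary centered Gaussian sequence, and let $Z_n=X_1+\dots+X_n$. Assume that $\EE[Z_n^2]=n^{2H}\ell(n)$ with $H\in(0,1)$ and $\ell$ slowly varying. Then, for every $b\in\RR$,
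\[
\PP(Z_n^*\le b)\sim V(b)\,H\mu_H\,n^{H-1}\sqrt{\ell(n)},\qquad 0<V(b)<\infty .
\]
\end{coro}

For $Z=B_H$, Theorem~\ref{thm:main} gives $p_T(1)\sim c_HT^{H-1}$ with $c_H=V(1)H\mu_H$. Self-similarity lets us replace the logarithmic cutoff by a power weight, and this yields an error term.

\begin{thm}[Fractional Brownian motion]\label{thm:fbm}
For every $H\in(0,1)$ there is $c_H\in(0,\infty)$ such that, for every $\delta<\min(H,1-H)$,
\[
\PP\Big(\max_{t\in[0,T]}B_H(t)\le1\Big)=c_H\,T^{H-1}\big(1+O(T^{-\delta})\big),\qquad T\to\infty .
\]
\end{thm}

We do not claim that this range of $\delta$ is optimal: for $H=1/2$ the relative error has order $1/T$.

In the rest of this section $Z=B_H$, so that $K(s,t)\ge\frac12\min(s,t)^{2H}$ for $s,t>0$. Fix $0<\delta<\min(H,1-H)$. Fix also a smooth function $\chi:(0,\infty)\to[0,1]$ equal to $0$ on $(0,1/2]$ and to $1$ on $[1,\infty)$. Constants may now depend on $\delta$ and $\chi$.

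\begin{lem}\label{lem:weight}
For every finitely supported $\eta:(0,\infty)\to\RR$ and every $\varepsilon\in(0,1]$,
\[
\Big|\sum_t\eta(t)\chi(t/\varepsilon)\Big|^2\le C\varepsilon^{-2H}\sum_tt^{-2\delta}\eta(t)K\eta(t).
\]
\end{lem}

\begin{proof}
\emph{Step 1: The Lamperti transform.} We recall the computation of its spectral density. We have $K(s,t)=(st)^HR(\log(t/s))$, where $R$ is even and, for $u\ge0$,
\[
2R(u)=e^{-Hu}+e^{Hu}-e^{Hu}(1-e^{-u})^{2H}=O\big(e^{-\min(H,1-H)u}\big).
\]
For $\operatorname{Re}z>H$,
\[
2\int_0^\infty e^{-zu}R(u)\,du=\frac1{z+H}+\frac1{z-H}-\frac{\Gamma(2H+1)\Gamma(z-H)}{\Gamma(z+H+1)} .
\]
Continue this identity analytically, add its values at $z$ and $-z$, and use the reflection formula. For $|\operatorname{Re}z|<\min(H,1-H)$ this gives
\begin{align*}
S(z):=\int_\RR e^{-zu}R(u)\,du&=\frac{\Gamma(2H+1)\sin(\pi H)}\pi\cos(\pi z)\,\Gamma(z-H)\Gamma(-z-H)\\
&=S(0)\prod_{n\ge0}\frac{1-z^2/(n+\frac12)^2}{1-z^2/(n-H)^2},
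\end{align*}
with $S(0)>0$. There is no zero on the line $\operatorname{Re}z=\delta$. So Stirling's formula shows that $|S(\delta+i\xi)|$ lies between two positive multiples of $(1+|\xi|)^{-1-2H}$.

\emph{Step 2: The argument of $S$.} By conjugation it suffices to consider $\xi\ge0$. For $a>\delta$ let
\[
\theta(a):=\arctan\frac{2\delta\xi}{a^2-\delta^2+\xi^2}\in[0,\pi/2),
\]
which is nonincreasing in $a$. By the product formula, an argument of $S(\delta+i\xi)$ is
\[
\Theta=\theta(H)-\theta(\tfrac12)+\theta(1-H)-\theta(\tfrac32)+\theta(2-H)-\theta(\tfrac52)+\cdots .
\]
If $H\le1/2$, this is an alternating series with nonincreasing terms, so $0\le\Theta\le\theta(H)<\pi/2$.

If $H>1/2$, then $\theta(n+1-H)\ge\theta(n+\frac12)$ for all $n\ge0$, so $\Theta\ge0$. Moreover
\[
\Theta-\theta(2-H)=\theta(1-H)-\theta(\tfrac12)+\theta(H)-\theta(\tfrac32)+\theta(3-H)-\theta(\tfrac52)+\cdots
\]
is alternating with nonincreasing terms. Thus $\Theta\le\theta(1-H)+\theta(2-H)$. This sum is less than $\pi/2$, because $2-H>1+\delta$ and $\delta<1/2$ imply
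\[
\tan\theta(1-H)\,\tan\theta(2-H)\le\frac{4\delta^2}{(2-H)^2-\delta^2}<1 .
\]
In both cases the upper bound on $\Theta$ is continuous in $\xi$ and tends to $0$ at infinity. It is therefore bounded away from $\pi/2$, and
\[
\operatorname{Re}S(\delta+i\xi)\ge c\,(1+|\xi|)^{-1-2H},\qquad\xi\in\RR .
\]

\emph{Step 3: Duality.} Put $\tilde\eta(\xi):=\sum_t\eta(t)t^{H-\delta+i\xi}$. The Fourier transform of $R(u)\cosh(\delta u)$ is $\operatorname{Re}S(\delta+i\xi)$. Symmetrizing the double sum and using Fourier inversion, we obtain
\[
\sum_tt^{-2\delta}\eta(t)K\eta(t)=\frac1{2\pi}\int_\RR|\tilde\eta(\xi)|^2\operatorname{Re}S(\delta+i\xi)\,d\xi
\ge c\int_\RR\frac{|\tilde\eta(\xi)|^2}{(1+|\xi|)^{1+2H}}\,d\xi .
\]
Since $\delta<H$, the function $G(u):=e^{(\delta-H)u}\chi(e^u)$ is a Schwartz function. Its Fourier transform $\hat G$ satisfies
\[
\sum_t\eta(t)\chi(t/\varepsilon)=\frac{\varepsilon^{\delta-H}}{2\pi}\int_\RR\hat G(\xi)\,\varepsilon^{-i\xi}\,\tilde\eta(\xi)\,d\xi .
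\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fbm}]
Write $q(T):=p_T(1)$, so that $q(T)\sim c_HT^{H-1}$ by Theorem~\ref{thm:main}. Let $T$ be large and $\varepsilon:=(\log T)^{-1/H}$. Let $A'\subset(0,2T]$ be finite, let $A:=A'\cap(0,T]$, and let $b\in[1,2^H]$.

\emph{Step 1: Weighted energy estimate.} Apply Lemma~\ref{lem:coupling} with $f=b$. Both energies in \eqref{eq:energy} are at most $-2\log q(2T)\le C\log T$. On $A'\setminus A\subset(T,2T]$ we have $\zeta=\Lambda^{A'}$, and the lower bound on $K$ gives
\[
\sum_{t\in A'\setminus A}t^H\Lambda^{A'}(t)\le C\langle\Lambda^{A'},K\Lambda^{A'}\rangle^{1/2}.
\]
Use \eqref{eq:sign} on $A$, and $|K\zeta(t)|\le t^H\langle\zeta,K\zeta\rangle^{1/2}$ on $A'\setminus A$. This yields
\[
\bE\sum_tt^{-2\delta}\zeta(t)K\zeta(t)\le CT^{-2\delta}\,\bE\big[\langle\Lambda^{A'},K\Lambda^{A'}\rangle^{1/2}\langle\zeta,K\zeta\rangle^{1/2}\big]\le CT^{-2\delta}\log T .
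\]
Since $\zeta_0=\bE[\zeta]$, we may apply Lemma~\ref{lem:weight} and Jensen's inequality, and then let $\beta\to\infty$. We get
\begin{equation}\label{eq:far}
\Big|\sum_t\big(\lambda_{A'}^b(t)-\lambda_A^b(t)\big)\chi(t/\varepsilon)\Big|\le CT^{-\delta}(\log T)^{3/2}.
\end{equation}

\emph{Step 2: Small times.} As $K\ge0$ on positive times, Slepian's inequality gives
\[
P_A\big(b-\tfrac12\ind_{(0,\varepsilon]}\big)\ge P_{A\setminus(0,\varepsilon]}(b)\,P_{A\cap(0,\varepsilon]}(b-\tfrac12)\ge P_A(b)\,\PP(M_\varepsilon\le\tfrac12).
\]
By the concavity of $\log P_A$, self-similarity and the Gaussian tail of $M_1$,
\[
\frac12\sum_{t\le\varepsilon}\lambda_A^b(t)\le-\log\PP\big(M_1\le\tfrac12\log T\big)=O(T^{-1}).
\]
The same holds for $A'$. Hence \eqref{eq:far} remains true without the factor $\chi(t/\varepsilon)$.

\emph{Step 3: Conclusion.} We have $\sum_t\lambda_A^b(t)=\frac d{db}\log P_A(b)$, and likewise for $A'$. Integrate over $b\in[1,2^H]$, and let $A'$ increase to a dense subset of $(0,2T]$. Since $p_T(2^H)=q(T/2)$, we obtain
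\[
\Big|\log\frac{q(T)^2}{q(2T)\,q(T/2)}\Big|\le CT^{-\delta}(\log T)^{3/2}.
\]
Put $e(T):=\log(T^{1-H}q(T)/c_H)$ and $d(T):=e(2T)-e(T)$. Both tend to $0$, and the last display bounds $|d(T)-d(T/2)|$. Summing along $2T,4T,\dots$ gives $d(T)=O(T^{-\delta}(\log T)^{3/2})$. A second summation gives the same bound for $e(T)$. As $\delta<\min(H,1-H)$ is arbitrary, the logarithm can be dropped.
\end{proof}

\section{A non-Gaussian example}\label{sec:example}

Theorem~\ref{thm:main} might suggest that $\PP(Z_n^*<0)$ always has order $\EE[Z_n^*]/n$ under the assumptions of \cite[Theorem 4(ii)]{AGP}. This is false, even for a small perturbation of the simple random walk.

\begin{prop}
There is a centered integer-valued process $(Z_n)_{n\ge0}$ with stationary increments such that
\begin{itemize}
\item $\EE[e^{cZ_1^2}]<\infty$ for some $c>0$;
\item $\EE[Z_n^*]\sim\sqrt{2n/\pi}$, and $\|\max_{k\le n}|Z_k|\|_p=O(\sqrt n)$ for all $p<\infty$;
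\item $\PP(Z_n^*<0)\le C(n\log n)^{-1/2}$ for infinitely many $n$.
\end{itemize}
\end{prop}

For this process, \cite[Theorem 4(ii)]{AGP} gives the lower bound $c(n\log n)^{-1/2}$. That bound is therefore attained along a subsequence.

\begin{proof}
Let $(S_k)$ be a simple symmetric random walk, and let $U$ be an independent $2$-adic integer with the Haar distribution. Put $n_r:=2^{4^r}$ and $\tau_k:=\inf\{l\ge1:S_{k+l}\ge S_k\}$, which is almost surely finite. With the convention $\max\emptyset=0$, define
\[
g_k:=\max\big\{2^{r+1}:\ r\ge1,\ \tau_k>n_r,\ 2^r\text{ divides }U+S_k\big\},\qquad Z_k:=S_k+g_k-g_0 .
\]
The sequence $\big(U+S_k,(S_{k+l}-S_k)_{l\ge0}\big)_{k\ge0}$ is stationary, so $Z$ has stationary increments. Moreover,
\begin{equation}\label{eq:g}
\PP(g_0\ge2^{r+1})=2^{-r}\,\PP(\tau_0>n_r)\le C2^{-r}n_r^{-1/2}.
\end{equation}
Thus $g_0$ has a Gaussian tail bound, $Z$ is centered, and $\|\max_{k\le n}g_k\|_p=O(\sqrt{\log n})$. The first two claims follow from the corresponding facts for $S$.

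Now let $n:=2n_r$, and consider the event $E:=\{Z_n^*<0,\ g_0\le2^r\}$. On $E$ we have $S_k+g_k<2^r$ for $1\le k\le n$. We claim that, on $E$, $|S_k|\le2^r$ for some $k\in[n_r,n]$.

Otherwise $S_k<-2^r$ for all $k\in[n_r,n]$. Let $x\in\{-2^r,\dots,-1\}$ be such that $2^r$ divides $U+x$, and let $k$ be the last visit of $S$ to $x$ before time $n_r$. Then $\tau_k>n_r$, so $g_k\ge2^{r+1}$ and $S_k+g_k\ge2^r$. This is a contradiction.

The reflection principle gives
\[
\PP\Big(\max_{l\le k}S_l<2^r,\ |S_k|\le2^r\Big)\le\frac{C8^r}{k^{3/2}},\qquad
\PP\Big(\max_{l\le m}S_l<2^{r+1}\Big)\le\frac{C2^r}{\sqrt{m+1}} .
\]
By the Markov property of $S$ at time $k$,
\[
\PP(E)\le C16^r\sum_{k=n_r}^nk^{-3/2}(n-k+1)^{-1/2}\le\frac{C16^r}n .
\]
Since $4^r=\log_2n_r$, this bound and \eqref{eq:g} give
\[
\PP(Z_n^*<0)\le\frac C{\sqrt{n\log n}}+\frac{C(\log n)^2}n .\qedhere
\]
\end{proof}

\end{document}
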